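\documentclass[twoside,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\gi}{\mathfrak i}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gk}{\mathfrak k}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sJ}{\mathsf J}
\newcommand{\Sec}{\mathsf{Sec}}
\newcommand{\xd}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
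\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Lie's third theorem\\ for Kirillov and Lie algebroid brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Lie's third theorem holds, with no obstruction, for Kirillov brackets and for Lie algebroid brackets: the compactly supported sections always form the Lie algebra of a regular Lie group. In particular, the smooth functions on any closed Poisson or Jacobi manifold form the Lie algebra of a regular Fr\'echet--Lie group. No global groupoid is assumed to exist. The monodromy which obstructs the integration of a Lie algebroid is shown to vanish on the spheres that matter for its Lie algebra of sections. It decides instead whether certain subgroups of finite codimension are closed. The theorem does not extend to local Lie algebras with two-dimensional fibres, nor to the Lie algebras of contact Courant algebroids.
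\end{abstract}

\section{Introduction}

The Poisson bracket of functions is among the oldest Lie brackets, and Lie himself thought of it as the infinitesimal form of a group. Kirillov \cite{Ki} found its natural generality by describing all local Lie brackets on sections of a line bundle. On a trivial bundle these are the {\it Jacobi brackets} of Lichnerowicz \cite{Li}. Grabowski \cite{Gr13} calls them {\it Kirillov brackets} and treats them as homogeneous Poisson structures on principal $\R^\times$-bundles. In his picture the first jet bundle $\sJ^1L$ plays the role of the cotangent bundle: it is both a canonical contact manifold and a Lie algebroid.

A basic question about a Lie algebra is whether it comes from a Lie group. In infinite dimensions the answer can be negative, as van Est and Korthagen \cite{EK} and Douady and Lazard \cite{DL} discovered; see \cite{Ne06} for a survey. For the bracket of a closed symplectic or contact manifold the answer is positive, and the group is built from diffeomorphisms \cite{KM}. A general Kirillov bracket, however, has singular leaves and may have an infinite-dimensional centre which no diffeomorphism detects.

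Symplectic groupoids \cite{Ka,We,CDW} and contact groupoids \cite{KSB,Da} provide a finite-dimensional substitute for the missing group. When the groupoid exists, a group is recovered from its Lagrangian or Legendrian bisections \cite{Da,Ry1,Sm}. In the same way, the bisections of a Lie groupoid form a Lie group whose Lie algebra consists of sections of the Lie algebroid \cite{Ry2,SW1}.

But the groupoid need not exist. Almeida and Molino \cite{AM} gave the first non-integrable Lie algebroid, and Crainic and Fernandes \cite{CF1} showed that the obstruction is the failure of the {\it monodromy groups} to be uniformly discrete (see also \cite{AG}). The obstruction occurs already for simple Poisson structures on $\R^3$ \cite{CF2}. The contact groupoid of a Poisson manifold is subject to a further prequantization condition \cite{CZ}. The usual response has been to enlarge the class of global objects, admitting stacks \cite{TZ} or higher groupoids \cite{SS,RW}.

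We show that for the Lie algebra itself no enlargement is needed.

\medskip\noindent
{\it For every Kirillov bracket, and for every Lie algebroid, the compactly supported sections form the Lie algebra of a regular Lie group.}

\medskip
The reason is topological. A local groupoid always exists, and its bisections form a local Lie group. The difficulty is to embed this local group in a global one. Suppose that a small bisection becomes trivial in the group generated by the local one. Then its value at each point is the monodromy of a sphere in the leaf $S$ through that point. This alone says little, because monodromy groups can be dense. However, the spheres through the different points of $S$ fit together into a map $S^2\times S\to S$ extending the identity. An argument of Gottlieb \cite{Go} shows that such spheres have finite order in $\pi_2(S)$. Small monodromy elements have no torsion, so the bisection was trivial from the start.

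Several ingredients are known. The group of paths modulo homotopy is that of Duistermaat and Kolk \cite{DK}. The monodromy is that of \cite{CF1}, and the local contact model comes from \cite{CM} (cf.\ \cite{BGG,CS,CMS}). The closest earlier work is by Schmeding and Wockel \cite{SW1,SW2}, who raised the problem of comparing the integrability of a Lie algebroid with that of its Lie algebra of sections. They studied it for the prequantization algebroid of a closed two-form. There, by Neeb's theory \cite{Ne04}, the Lie algebra sees only the periods over spheres swept out by diffeomorphisms, and the remaining periods bear on the closedness of a subgroup. To our knowledge, no general existence theorem was available without a global groupoid, even for Poisson brackets on closed manifolds. The results of this paper are:

\smallskip
-- the vanishing of all periods of these Lie algebras (Theorem \ref{tvan});

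-- Lie's third theorem for arbitrary Kirillov brackets and arbitrary Lie algebroids (Theorem \ref{tmain} and Corollary \ref{cmain});

-- a description of the Crainic--Fernandes obstruction in terms of subgroups of the resulting Lie group (Theorem \ref{tsub}).

\medskip
The paper is arranged as follows. Section 2 fixes the setting and states the results we quote. In Section 3 we put a local model of the Lie algebroid into a normal form, and in Section 4 we obtain from it a Maurer--Cartan form on an open set of sections. Section 5 introduces the group of paths and contains the key vanishing theorem. The smooth structure is built in Section 6. In Section 7 we return to monodromy, and Section 8 shows, by examples which include a contact Courant algebroid, where the theorem stops.

\section{Rudiments of local Lie algebras and their groups}

\subsection{Kirillov brackets and first jets}

Finite-dimensional manifolds are Hausdorff, second countable and purely even. We write $I=[0,1]$, and $\Sec_c(E)$ for the compactly supported sections of a vector bundle $E$.

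A {\it Kirillov bracket} on a real line bundle $L\to M$ is a Lie bracket on $\Sec(L)$ which is a first-order differential operator in each argument. By \cite{Ki}, every local Lie bracket on $\Sec(L)$ is of this kind.

We use the following description from \cite{Gr13}. Let $P=(L^*)^\times$ be the principal $\R^\times$-bundle of non-zero elements of $L^*$, with Euler vector field $\Delta$. A section $\sigma$ of $L$ is a 1-homogeneous function $\iota_\sigma$ on $P$. There is a unique Poisson tensor $\cJ$ on $P$ with
$$\{\iota_\sigma,\iota_{\sigma'}\}_\cJ=\iota_{[\sigma,\sigma']}\,,$$
and it has degree $-1$. The phase lift of the $\R^\times$-action makes $\sT^*P$ a principal bundle over $\sJ^1L$. The canonical symplectic form $\omega_P$ is 1-homogeneous and represents the canonical contact structure of $\sJ^1L$.

Sections of $\sJ^1L$ are the 1-homogeneous one-forms $\alpha$ on $P$, and $j^1\sigma$ corresponds to $\xd\iota_\sigma$. A section is Legendrian exactly when $\alpha$ is closed. Since $\alpha=\xd(i_\Delta\alpha)+i_\Delta\xd\alpha$, this happens exactly when the section is {\it holonomic}, i.e.\ of the form $j^1\sigma$. Finally, the cotangent Lie algebroid of $\cJ$ descends to $\sJ^1L$, and $[j^1\sigma,j^1\sigma']=j^1[\sigma,\sigma']$.

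We treat two cases at once. In each there is a Lie algebroid $A\to M$, with anchor $\rho$, and a Lie subalgebra $\g\subset\Sec_c(A)$.
\begin{description}
\item{(A)} $A$ is an arbitrary Lie algebroid and $\g=\Sec_c(A)$.
\item{(K)} $A=\sJ^1L$ for a Kirillov bracket on $L$, and $\g=\Sec_c(L)$, embedded by $j^1$.
\end{description}
In both cases the values at $x$ of the elements of $\g$ fill the fibre $A_x$.

\subsection{Regular Lie groups}

We use the convenient calculus of Kriegl and Michor \cite{KM}. A family of elements of $\Sec_c(E)$, depending on finitely many parameters, is {\it smooth} if it is smooth as a function of the point and the parameters, and if locally in the parameters its supports lie in one compact set. A set is {\it open} if its preimage under each smooth curve is open. A map is {\it smooth} if it takes smooth curves to smooth curves. By a {\it Whitney neighbourhood} we mean a set
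$$\{v\in\Sec_c(E):\ |j^kv(x)|<\varepsilon(x)\ \text{for all } x\}\,,$$
where $k$ is finite, $\varepsilon>0$ is continuous and $|\cdot|$ is a fibre metric. Such a set is open and convex.

A {\it Lie group} is a Hausdorff manifold in this sense with smooth multiplication and inversion. We define the bracket of its Lie algebra by right-invariant vector fields. The other convention gives an isomorphic Lie algebra, via $-\id$. The group is {\it regular} if each smooth curve in the Lie algebra is the right logarithmic derivative of a smooth curve $g(\tau)$ with $g(0)=1$, and $g(1)$ depends smoothly on the given curve. For compact $M$ the space $\Sec(E)$ is Fr\'echet, and these notions agree with those of Milnor \cite{Mi}. A simply connected regular Lie group is determined by its Lie algebra \cite[\S40]{KM}.

\subsection{Monodromy}

An {\it $A$-path} is a Lie algebroid morphism $\sT I\to A$. A {\it homotopy} of $A$-paths is a morphism $\sT I^2\to A$ which vanishes on the vectors tangent to the sides $\{0\}\times I$ and $\{1\}\times I$. For $x\in M$, let $\gi_x=\ker\rho_x$ be the isotropy Lie algebra and $K_x$ its simply connected Lie group. Each $c\in\gi_x$ defines a constant $A$-path.

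\begin{theorem}[Crainic--Fernandes \cite{CF1}]\label{tCF}
Let $A$ be a Lie algebroid and $S$ the leaf through $x$.
\begin{description}
\item{(a)} There is a homomorphism $\pa:\pi_2(S,x)\to K_x$, with values in the centre of $K_x$, with the following property. If a homotopy with base map $\gamma:(I^2,\pa I^2)\to(S,x)$ joins the zero path to the constant path $c\in\gi_x$, then $\exp c=\pa[\gamma]$.
\item{(b)} The central elements $c\in\gi_x$ for which such a homotopy exists form a group $N_x$. The Lie algebroid $A$ comes from a Lie groupoid if and only if some neighbourhood of its zero section contains no non-zero element of any $N_x$.
\item{(c)} Every Lie algebroid comes from a local Lie groupoid.
\end{description}
\end{theorem}

Connected normal Lie subgroups of a simply connected Lie group are simply connected \cite[Ch.~XII]{Ho}. Therefore
\begin{equation}\label{einj}
\exp:\gi_x\to K_x\quad\text{is injective on the centre of }\gi_x\,.
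\end{equation}
In particular, $N_x$ is countable. We will also use that leaves are initial submanifolds: a smooth map into $M$ with values in $S$ is smooth as a map into $S$.

\section{Realizations}

We need only a part of the structure of a local groupoid.

\begin{definition}
A {\it realization} of $A$ consists of a manifold $\Sigma\supset M$, a submersive retraction $t:\Sigma\to M$, and a Lie algebra homomorphism $a\mapsto\vec a$ from $\Sec(A)$ to vector fields on $\Sigma$, such that:
\begin{description}
\item{(i)} $\overrightarrow{fa}=(f\circ t)\,\vec a$ for $f\in C^\infty(M)$, and $\vec a$ is $t$-related to $\rho(a)$;
\item{(ii)} for $x\in M$, the map $a(x)\mapsto\vec a(x)$ identifies $A_x$ with a complement of $\sT_xM$ in $\sT_x\Sigma$.
\end{description}
\end{definition}

Every Lie algebroid has a realization, by Theorem \ref{tCF}(c): take the target map and the right-invariant vector fields of a local groupoid, near the units. In case (K) we choose a contact one.

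\begin{proposition}\label{pcont}
In case {\rm(K)} there is a realization in which $\Sigma$ is a contact manifold, and:
\begin{description}
\item{(a)} $\vec a$ is a contact vector field whenever $a$ is holonomic;
\item{(b)} if $b_\tau:M\to\Sigma$ is a smooth family of Legendrian embeddings, the maps $t\circ b_\tau$ are diffeomorphisms, and $\pa_\tau b_\tau=\vec a_\tau\circ b_\tau$, then each $a_\tau$ is holonomic;
\item{(c)} there is a contactomorphism $\psi$ from a neighbourhood of the zero section of the canonical contact manifold $\sJ^1L$ onto a neighbourhood of $M$ in $\Sigma$, which is the identity on $M$.
\end{description}
\end{proposition}

\begin{proof}
A linear connection on $\sJ^1L$ pulls back to an $\R^\times$-invariant connection on $\sT^*P$. Let $\chi_\tau$ be the flow of the spray whose value at $\xi\in\sT^*P$ is the horizontal lift of $\cJ^\#\xi$. Crainic and M\u{a}rcu\c{t} \cite{CM} proved that, for the appropriate sign of $\omega_P$, the form
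$$\omega=\int_0^1\chi_\tau^*\,\omega_P\,\xd\tau$$
is symplectic on a neighbourhood $\widetilde\Sigma$ of the zero section, and that the projection $\tilde t:\widetilde\Sigma\to P$ is a Poisson map. The spray is invariant. Hence $\omega$ is 1-homogeneous and $\widetilde\Sigma$ can be taken invariant. So $\Sigma=\widetilde\Sigma/\R^\times$ is a contact manifold, and $\tilde t$ induces $t:\Sigma\to M$.

Let $a\in\Sec(\sJ^1L)$ correspond to the one-form $\alpha$. The vector field $\omega^{-1}(\tilde t^{\,*}\alpha)$ is invariant, and we let $\vec a$ be its projection to $\Sigma$. Since $\tilde t$ is Poisson, $a\mapsto\vec a$ is a homomorphism satisfying (i). The zero section $P$ is fixed by $\chi_\tau$, so it is Lagrangian for $\omega$. It is transverse to the fibres of $\tilde t$, hence also to their symplectic orthogonals. These orthogonals are spanned by the fields $\omega^{-1}(\tilde t^{\,*}\alpha)$, which gives (ii).

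(a) For holonomic $a$, the field $\omega^{-1}(\tilde t^{\,*}\alpha)$ is invariant and Hamiltonian.

(b) The preimages $\Lambda_\tau\subset\widetilde\Sigma$ of $b_\tau(M)$ are Lagrangian, and they move with the velocity $Y_\tau=\omega^{-1}(\tilde t^{\,*}\alpha_\tau)$. Hence the Lie derivative of $\omega$ along $Y_\tau$, which is $\pm\tilde t^{\,*}\xd\alpha_\tau$, vanishes on $\Lambda_\tau$. As $\tilde t$ maps $\Lambda_\tau$ diffeomorphically onto $P$, we get $\xd\alpha_\tau=0$.

(c) Along the zero section, write tangent vectors as $(X,\xi)\in\sT P\oplus\sT^*P$. There $\sT\chi_\tau(X,\xi)=(X+\tau\cJ^\#\xi,\xi)$, so
$$(\omega-\omega_P)\big((X,\xi),(X',\xi')\big)=\pm\cJ(\xi,\xi')\,.$$
Thus the forms $\omega_P+r(\omega-\omega_P)$, $r\in I$, are symplectic near $P$. The one-form $i_\Delta(\omega-\omega_P)$, where $\Delta$ now generates the lifted action, is a homogeneous primitive of $\omega-\omega_P$. It vanishes at the points of $P$. Moser's vector field is therefore invariant and vanishes on $P$, and its flow descends to the required $\psi$.
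\end{proof}

From now on a realization is fixed, the contact one in case (K). The point of the next lemma is that one neighbourhood serves all leaves, however singular they are.

\begin{lemma}\label{lW}
A neighbourhood of $M$ in $\Sigma$ can be identified with an open disc bundle $s:W\to M$ in $A$, with $M$ as the zero section, in such a way that:
\begin{description}
\item{(W1)} the fields $\vec a$ are tangent to the fibres $W_x$, and $\theta(\vec a(u))=a(t(u))$ defines a fibrewise bijective Lie algebroid morphism $\theta:\sT W_x\to A$;
\item{(W2)} if $u\in W_x$ and $t(u)=x$, then $u\in\gi_x$, and $\theta$ takes the segment $\tau\mapsto\tau u$ to the constant $A$-path $u$;
\item{(W3)} if $u\in W_x\cap\gi_x$ and $e^{\ad u}=\id$ on $\gi_x$, then $u$ is central in $\gi_x$.
\end{description}
\end{lemma}

\begin{proof}
Choose a linear connection $\nabla$ on $A$. A {\it geodesic} is a $\nabla$-parallel curve $u(\tau)$ in $A$ whose base curve satisfies $\dot\gamma=\rho(u)$. For small $u\in A_x$, take the geodesic with $u(0)=u$. Let $z(\tau)$ be the curve in $\Sigma$ over $\gamma$ which starts at $x$ and has velocity $\overrightarrow{u(\tau)}$. Put $\operatorname{Exp}(u)=z(1)$. Rescaling time gives $z(\tau)=\operatorname{Exp}(\tau u)$.

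By (ii), $\operatorname{Exp}$ restricts to a diffeomorphism from a disc bundle $W$ onto a neighbourhood of $M$. Near $M$ the fields $\vec a$ span a foliation whose rank is that of $A$, and $\operatorname{Exp}(W_x)$ lies in its leaf through $x$. This proves (W1). By construction, $\theta$ takes the segment $\tau\mapsto\tau u$ to the geodesic of $u$, and $t(u)=\gamma(1)$.

In local coordinates the geodesic equations read $\dot\gamma=\rho(\gamma)u$ and $\dot u=-\Gamma(\gamma)(\dot\gamma,u)$. Differentiating the first one, we find
$$|\ddot\gamma|\le C\,|u|\,|\dot\gamma|\,,$$
with $C$ locally uniform on $M$. For small initial values, Gronwall's inequality gives $|\dot\gamma(\tau)-\dot\gamma(0)|\le\frac12|\dot\gamma(0)|$ on $I$. Then $\gamma(1)=\gamma(0)$ forces $\rho(u)=\dot\gamma(0)=0$, and the geodesic is constant. So (W2) holds after shrinking $W$.

The expression $T(a,a')=[a,a']-\nabla_{\rho(a)}a'+\nabla_{\rho(a')}a$ is a tensor, and it restricts to the bracket of each $\gi_x$. Shrink $W$ so that $\|T(u,\cdot)\|<1$ for $u\in W$. If $\|X\|<1$, the operator $\sum_{k\ge0}X^k/(k+1)!$ is invertible, so $e^X=\id$ implies $X=0$. This gives (W3).
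\end{proof}

\section{Bisections}

A {\it bisection} is a compactly supported section $b$ of $s:W\to M$ such that $t\circ b$ is a diffeomorphism of $M$. Every section which is small enough in the Whitney $C^1$-topology is a bisection.

We attach a bisection $b_v$ to each $v$ in a small Whitney neighbourhood $\cU\subset\g$. In case (A) we put $b_v=v$. In case (K), for $v\in\Sec_c(L)$, we put
$$b_v=\psi\circ j^1v\circ\big(s\circ\psi\circ j^1v\big)^{-1}\,.$$
This is the section of $s$ whose image is the Legendrian submanifold $\psi(j^1v(M))$. Conversely, let $b$ be a Legendrian bisection such that $\psi^{-1}\circ b$ is defined and projects to a diffeomorphism of $M$. Then the image of $\psi^{-1}\circ b$ is that of a Legendrian, hence holonomic, section $j^1v$. In both cases $v\mapsto b_v$ is injective, $b_0=0$, and both this map and its inverse preserve smooth families.

For a smooth curve $v(\tau)$ in $\cU$, the velocity of $b_{v(\tau)}(x)$ is tangent to $W_x$. We can therefore define $\kappa(\dot v)\in\Sec_c(A)$ by
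\begin{equation}\label{ekappa}
\kappa(\dot v)=\theta\big(\pa_\tau b_v\big)\circ(t\circ b_v)^{-1}\,,\qquad\text{equivalently}\qquad
\pa_\tau b_v=\overrightarrow{\kappa(\dot v)}\circ b_v\,.
\end{equation}
In case (K) this section is holonomic, by Proposition \ref{pcont}(b). Thus in both cases $\kappa$ is a smooth $\g$-valued one-form on $\cU$.

We call a $\g$-valued one-form $\beta$ {\it flat} if $\xd\beta(\xi,\eta)+[\beta(\xi),\beta(\eta)]=0$. A {\it development} of a curve $a(\tau)$ in $\g$ is a curve $v(\tau)$ in $\cU$ with $\kappa(\dot v)=a$.

\begin{proposition}\label{pkappa}
\begin{description}
\item{(a)} The form $\kappa$ is flat. Each $\kappa_v:\g\to\g$ is invertible, and $(v,a)\mapsto\kappa_v^{-1}a$ is smooth.
\item{(b)} A development is determined by its value at one time. For a smooth family of curves $a(\cdot,p)$ and smooth initial values $v_0(p)\in\cU$, the maximal developments are defined on an open set of $(\tau,p)$ and are smooth there.
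\item{(c)} For each Whitney neighbourhood $\cU'\subset\cU$ there is a Whitney neighbourhood $\cV\subset\cU'$ with the following property. If $v,v'\in\cV$, the curve $a(\tau)=-\kappa_{(1-\tau)v'}(v')$ has a development $I\to\cU'$ starting at $v$.
\end{description}
\end{proposition}

\begin{proof}
For a two-parameter family $v(\tau,r)$ put $b=b_v$, $a=\kappa(\pa_\tau v)$ and $c=\kappa(\pa_rv)$. Equality of the mixed derivatives of $b$, together with \eqref{ekappa}, gives
$$\overrightarrow{\big(\pa_\tau c-\pa_ra+[a,c]\big)}\circ b=0\,.$$
Since $t\circ b$ is onto, (W1) gives $\pa_\tau c-\pa_ra+[a,c]=0$. So $\kappa$ is flat.

By \eqref{ekappa}, $v(\tau)$ is a development of $a$ exactly when each curve $\tau\mapsto b_{v(\tau)}(x)$ is an integral curve of $\vec a(\tau)$ in $W$. This gives uniqueness. For existence, move $b_{v_0(p)}$ by the flow of $\vec a(\tau,p)$. Points over the complement of a compact set stay at rest, so the ordinary theory of differential equations yields a smooth family of sections of $s$ on an open set of $(\tau,p)$. In case (K) these sections are Legendrian, by Proposition \ref{pcont}(a). Within such a family, being of the form $b_v$ with $v\in\cU$ is an open condition. This proves (b). The equation $\pa_\tau b=\vec a\circ b$ also expresses $\dot v$ smoothly in terms of $v$ and $a$, which completes (a).

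In (c), the curve $a$ is obtained from a finite jet of $v'$ by composing with fixed smooth maps, and by composing and inverting diffeomorphisms close to the identity. Its development is obtained by the same operations and by the flow of $\vec a$, started at $b_v$. All of this produces the zero section when $v=v'=0$. Over a compact subset of $M$, the result exists for $\tau\in I$ and is as $C^k$-small as we wish, provided that $v$ and $v'$ are small enough, with finitely many derivatives, over a compact neighbourhood of that subset. The number of derivatives depends only on $k$. Applying this to a locally finite cover of $M$ by compact sets, we obtain $\cV$.
\end{proof}

\section{Paths and periods}

\subsection{The group of paths}

A {\it path} is a smooth $\g$-valued one-form $a(\tau)\xd\tau$ on $I$. A {\it homotopy} from $a_0$ to $a_1$ is a flat form $a\,\xd\tau+c\,\xd r$ on $I^2$ with $a(\cdot,i)=a_i$ for $i=0,1$ and $c(0,\cdot)=c(1,\cdot)=0$.

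Pull-backs of flat forms are flat. So the usual reparametrization arguments for the fundamental group apply. Homotopy is an equivalence relation, and the classes $[a]$ form a group $G$ under concatenation, with inverse given by reversal. In a product $gg'$ the path $g'$ comes first. Moreover, a flat form on $I^2$ gives the same class along any two curves with the same end points.

Define $\Phi:\cU\to G$ by the radial path,
$$\Phi(v)=\big[\kappa_{\tau v}(v)\,\xd\tau\big]\,.$$
For any smooth curve $v:I\to\cU$, pulling $\kappa$ back by $(\tau,r)\mapsto r\,v(\tau)$ shows that
\begin{equation}\label{epath}
[v^*\kappa]=\Phi(v(1))\,\Phi(v(0))^{-1}\,.
\end{equation}

Flat forms can be evaluated at points of $M$. Let $\beta$ be flat on $I^k$, $k=1,2$. The vector fields $\xi+\rho(\beta(\xi))$, for $\xi$ tangent to $I^k$, define a flat connection on $I^k\times M\to I^k$. It is complete because supports are compact. Let $\varphi_z$, $z\in I^k$, be the diffeomorphisms of $M$ given by parallel transport from $0$ to $z$. Flatness of $\beta$ implies that
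$$\ev_x\beta:\sT I^k\to A\,,\qquad \sT_zI^k\ni\xi\mapsto\beta(\xi)\big(\varphi_z(x)\big)\,,$$
is a Lie algebroid morphism. Thus $\ev_x$ takes paths to $A$-paths and homotopies to homotopies.

\begin{lemma}\label{lloop}
Let $v\in\cU$, and let $a$ be its radial path. The flow of $\rho(a)$ is $t\circ b_{\tau v}$. If $t(b_v(y))=y$, then $b_v(y)\in\gi_y$, and the map
\begin{equation}\label{ehom}
(\tau,r)\mapsto(1-r)\,b_{\tau v}(y)+r\tau\,b_v(y)\in W_y\,,
\end{equation}
followed by $\theta$, is a homotopy from $\ev_ya$ to the constant $A$-path $b_v(y)$.
\end{lemma}

\begin{proof}
The first claim and the equality $\ev_ya=\theta(\pa_\tau b_{\tau v}(y))$ follow from \eqref{ekappa}. The fibre $W_y$ is convex, and the map \eqref{ehom} is constant on the sides $\tau=0$ and $\tau=1$. Now apply (W1) and (W2).
\end{proof}

\subsection{Vanishing of periods}

The following lemma is essentially due to Gottlieb \cite{Go}. Leaves can have infinitely generated homology, so we include the proof.

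\begin{lemma}\label{lGot}
Let $S$ be a connected finite-dimensional manifold, and let $F:S^2\times S\to S$ be continuous with $F(*,y)=y$ for all $y$. Then $[F(\cdot,x)]\in\pi_2(S,x)$ has finite order.
\end{lemma}

\begin{proof}
Lifting $F$ to the universal cover, we may assume that $S$ is simply connected. Then $\pi_2(S)=H_2(S;\mathbb Z)$. Take $\eta\in H^2(S;\R)$, and let $\lambda$ be its value on $[F(\cdot,x)]$. With $\mu$ the generator of $H^2(S^2)$, the K\"unneth formula gives
$$F^*\eta=1\times\eta+\lambda\,\mu\times1\,.$$
As $S$ is finite-dimensional, there is a smallest $n\ge1$ with $\eta^n=0$. Then
$$0=F^*\eta^n=n\lambda\,\mu\times\eta^{n-1}\,,$$
so $\lambda=0$. Thus every homomorphism $H_2(S;\mathbb Z)\to\R$ vanishes on our class, which is therefore torsion.
\end{proof}

\begin{theorem}\label{tvan}
If $v\in\cU$ and $\Phi(v)=1$, then $v=0$.
\end{theorem}

\begin{proof}
Let $a$ be the radial path of $v$, and let $\beta$ be a homotopy from $0$ to $a$, with diffeomorphisms $\varphi_{(\tau,r)}$. The form $\beta$ vanishes along the three sides $\tau=0$, $r=0$ and $\tau=1$, so $\varphi=\id$ there. By Lemma \ref{lloop}, $t\circ b_v=\varphi_{(1,1)}=\id$, and $b_v(y)\in\gi_y$ for all $y\in M$.

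For each $y$, concatenate $\ev_y\beta$ with the homotopy \eqref{ehom}, using a reparametrization in $r$ which does not depend on $y$. The result is a homotopy from the zero path at $y$ to the constant path $b_v(y)$. It depends smoothly on $y$, and its base map sends $\pa I^2$ to $y$.

Fix $x\in M$, and let $S$ be its leaf. For $y\in S$ the base maps take values in $S$. Since $S$ is initial, they form a smooth map
$$F:I^2\times S\to S\,,\qquad F(z,y)=y\quad\text{for }z\in\pa I^2\,.$$
By Lemma \ref{lGot}, the class $[F(\cdot,x)]\in\pi_2(S,x)$ has some finite order $n$.

Put $c=b_v(x)$. Theorem \ref{tCF}(a) gives $\exp c=\pa[F(\cdot,x)]$. Hence $\exp c$ is central in $K_x$, and $\exp(nc)=1$. The first property gives $e^{\ad c}=\id$, so $c$ is central in $\gi_x$ by (W3). The second then gives $nc=0$, by \eqref{einj}. As $x$ was arbitrary, $b_v=0$, and so $v=0$.
\end{proof}

\begin{corollary}\label{cinj}
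There are Whitney neighbourhoods $\cV'\subset\cV\subset\cU$ such that $\Phi$ is injective on $\cV$ and $\Phi(\cV')^{-1}\Phi(\cV')\subset\Phi(\cV)$.
\end{corollary}

\begin{proof}
Let $\cV$ be given by Proposition \ref{pkappa}(c) for $\cU'=\cU$, and take $v,v'\in\cV$. The curve $a$ of that statement is developed by $\tau\mapsto(1-\tau)v'$, so its class is $\Phi(v')^{-1}$. Let $w$ be the end point of its development starting at $v$. By \eqref{epath},
$$\Phi(w)=\Phi(v')^{-1}\Phi(v)\,.$$
If $\Phi(v)=\Phi(v')$, then $w=0$ by Theorem \ref{tvan}. The two developments of $a$ then end at the same point, so they coincide, and $v=v'$. To obtain $\cV'$, apply Proposition \ref{pkappa}(c) again with $\cU'=\cV$ and use the same formula.
\end{proof}

\section{Lie's third theorem}

\begin{theorem}\label{tmain}
In both cases {\rm(A)} and {\rm(K)}, the group $G$ is a connected and simply connected regular Lie group with Lie algebra $\g$. It acts smoothly on $M$, with infinitesimal generators $\rho(a)$, and its orbits are the leaves of $A$.
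\end{theorem}

\begin{proof}
{\it The atlas.} For $h\in G$ consider the injective map $\Phi_h:\cV\to G$, $v\mapsto\Phi(v)h$. The images of these maps cover $G$. Let $v(\tau)$ be a smooth curve in $\cV$ with $\Phi_h(v(\tau_0))=\Phi_{h'}(v'_0)$. For $\tau$ near $\tau_0$, let $v'(\tau)\in\cV$ be the development of $\kappa(\dot v)$ with $v'(\tau_0)=v'_0$. By \eqref{epath},
$$\Phi(v(\tau))\,\Phi(v(\tau_0))^{-1}=\Phi(v'(\tau))\,\Phi(v'_0)^{-1}\,,$$
so $\Phi_h(v(\tau))=\Phi_{h'}(v'(\tau))$. Thus overlaps are open, and the transition maps are smooth and preserve $\kappa$. This makes $G$ a manifold carrying a $\g$-valued one-form, which we again denote by $\kappa$. Right translations permute the charts, so they are diffeomorphisms preserving $\kappa$.

\smallskip
{\it Separation.} It suffices to separate $1$ from any $g\ne1$. If $g\in\Phi(\cV)$, this can be done in the chart. Otherwise the open sets $\Phi(\cV')$ and $\Phi(\cV')g$ are disjoint, by Corollary \ref{cinj}.

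\smallskip
{\it Families of paths.} Let $a(\tau,p)$ be a smooth family in $\g$, and let $g(\tau,p)\in G$ be the class of $a(\cdot,p)$ restricted to the interval from $0$ to $\tau$. We claim that $g$ is smooth and that $\kappa(\pa_\tau g)=a$.

By \eqref{epath}, if $v(\tau)\in\cV$ develops $a(\cdot,p)$ on an interval and $g(\tau,p)=\Phi_h(v(\tau))$ at one time, then this equality holds on the whole interval. Fix $p_0$. Developing from $0\in\cV$, we see that near each time the curve $g(\cdot,p_0)$ is a development in some chart. Cover a given compact time interval containing $0$ by finitely many consecutive intervals of this kind. Suppose that $g$ is smooth in $p$, near $p_0$, at the beginning of one of them. By Proposition \ref{pkappa}(b), for $p$ near $p_0$ the developments exist across this interval, stay in $\cV$, and are smooth in $(\tau,p)$. Since $g(0,p)=1$, the claim follows by induction.

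\smallskip
{\it The group operations.} Conversely, a smooth curve in $G$ is locally of the form $\Phi(v(p))h$. It is therefore locally represented by a smooth family of paths, namely a fixed path for $h$ followed by the radial path of $v(p)$. Concatenation and reversal preserve smooth families. By the claim, multiplication and inversion take smooth curves to smooth curves, so $G$ is a Lie group.

\smallskip
{\it The Lie algebra and regularity.} By Proposition \ref{pkappa}(a), the right-invariant form $\kappa$ identifies $\g$ with the space of right-invariant vector fields. Flatness of $\kappa$ says that this identification preserves brackets. So $\kappa(\dot g)$ is the right logarithmic derivative of a curve $g$, and the claim above is precisely regularity. It also shows that $G$ is connected.

If $g(\tau)$ is a smooth loop at $1$ and $a=\kappa(\dot g)$, then $[a]=g(1)=1$. A homotopy from $a$ to $0$ is a smooth family of paths of class $1$, and the claim turns it into a contraction of the loop. Hence $G$ is simply connected.

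\smallskip
{\it The action.} Let $[a]$ act by the time-one flow of $\rho(a)$. This does not depend on the representative, because $\varphi_{(1,r)}$ is independent of $r$ for a homotopy. The action is smooth, since smooth curves in $G$ are locally represented by smooth families of paths. The fields $\rho(a)$, $a\in\g$, span $\rho(A)$, so the orbits are the leaves.
\end{proof}

\begin{corollary}\label{cmain}
Each of the following is the Lie algebra of a simply connected regular Lie group, unique up to isomorphism:
\begin{description}
\item{(a)} $\Sec_c(L)$, for any local Lie bracket on a real line bundle $L$;
\item{(b)} $C_c^\infty(M)$, for any Poisson or Jacobi manifold $M$;
\item{(c)} $\Sec_c(A)$, for any Lie algebroid $A$.
\end{description}
If the base is compact, the group is a regular Fr\'echet--Lie group in the sense of Milnor.
\end{corollary}

\begin{remark}
The two cases form one natural class. Consider a Lie bracket on sections of a vector bundle $E$ for which every operator $[a,\cdot]$ is an infinitesimal automorphism of $E$. This means that $[a,fa']=f[a,a']+\hat a(f)a'$ for some vector field $\hat a$. By \cite{Gr03}, such a bracket is a Kirillov bracket if $E$ has rank one, and a Lie algebroid bracket if the rank is higher. So Lie's third theorem holds for all brackets of this class.
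\end{remark}

\begin{remark}
For a Poisson manifold, $G$ maps onto the group of compactly supported Hamiltonian diffeomorphisms. We make no claim that this quotient is itself a Lie group.
\end{remark}

\section{Monodromy revisited}

The obstruction to the existence of a groupoid can still be read from $G$. For $x\in M$ let
$$\gh_x=\{a\in\g:\ a(x)=0\}\,.$$
In case (K) this is the space of sections of $L$ with vanishing first jet at $x$. It is a closed subalgebra whose codimension is the rank of $A$. Let $H_x\subset G$ be the subgroup of classes of paths in $\gh_x$.

\begin{theorem}\label{tsub}
\begin{description}
\item{(a)} A class $[a]$ belongs to $H_x$ if and only if the $A$-path $\ev_xa$ is homotopic to zero.
\item{(b)} For $v\in\cU$, we have $\Phi(v)\in H_x$ if and only if $b_v(x)\in N_x$.
\item{(c)} The subgroup $H_x$ is closed if and only if the monodromy group $N_x$ is discrete.
\item{(d)} The Lie algebroid $A$ comes from a Lie groupoid if and only if there is a Whitney neighbourhood $\cU'\subset\cU$ such that, for all $x\in M$ and $v\in\cU'$, the condition $\Phi(v)\in H_x$ implies $b_v(x)=0$.
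\end{description}
\end{theorem}

\begin{proof}
(a) A path in $\gh_x$ evaluates to the zero path, and $\ev_x$ preserves homotopy. Conversely, let $u\,\xd\tau+w\,\xd r$ be a homotopy from the zero path to $\ev_xa$, with base map $\gamma$. We may take it independent of $r$ near $r=0$ and near $r=1$. A partition of unity gives a smooth family $a(\tau,r)\in\g$ whose value at $\gamma(\tau,r)$ is $u(\tau,r)$, with $a(\cdot,0)=0$ and $a(\cdot,1)=a$.

Let $g(\tau,r)\in G$ be the corresponding smooth family, and write $g^*\kappa=a\,\xd\tau+c\,\xd r$. This form is flat, and $c(0,\cdot)=0$. Its evaluation at $x$ is a morphism with base map $\gamma$ and with $\xd\tau$-component $u$. The $\xd r$-component of such a morphism solves a linear differential equation in $\tau$, with zero initial value \cite[Section 1]{CF1}. It therefore equals $w$. In particular $c(1,r)(x)=w(1,r)=0$. So $c(1,r)\xd r$ is a path in $\gh_x$, and its class is $g(1,1)g(1,0)^{-1}=[a]$.

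(b) If $\Phi(v)\in H_x$, then $t(b_v(x))=x$. By (a) and Lemma \ref{lloop}, the constant path $b_v(x)$ is homotopic to zero. Theorem \ref{tCF}(a) and (W3) show that $b_v(x)$ is central, so $b_v(x)\in N_x$. Conversely, if $b_v(x)\in N_x$, then its geodesic is constant and $t(b_v(x))=x$. Now Lemma \ref{lloop} and (a) give $\Phi(v)\in H_x$.

For (c) and (d), choose $a_1,\dots,a_k\in\g$ whose values form a basis of $A_x$. For small $\lambda\in\R^k$, let $v(\lambda)$ be the end point of the development of the constant path $\sum\lambda_ia_i$ starting at $0$. By \eqref{ekappa}, the fibre-preserving map
\begin{equation}\label{eopen}
(\lambda,y)\mapsto b_{v(\lambda)}(y)\in W
\end{equation}
is a local diffeomorphism at $(0,x)$.

(c) Put $V=\Phi(\cV)$. If $N_x$ is discrete, then $H_x\cap V$ is closed in $V$, by (b). Given $g$ in the closure of $H_x$, choose $h\in H_x\cap V^{-1}g$. Then $gh^{-1}$ lies in $V$ and in the closure of $H_x$, hence in $H_x$. So $H_x$ is closed. Conversely, if $H_x$ is closed, then (b) and \eqref{eopen} show that $N_x$ is closed near $0$, hence closed. A closed countable subgroup of a finite-dimensional vector space is discrete.

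(d) By \eqref{eopen}, the values of the bisections $b_v$, $v\in\cU'$, fill a neighbourhood of the zero section of $A$. They lie in any prescribed neighbourhood when $\cU'$ is small. Now use (b) and Theorem \ref{tCF}(b).
\end{proof}

\begin{example}
A closed two-form $\eta$ on $M$ defines a Lie algebroid $A=\sT M\oplus\R$ with bracket
$$[(X,f),(Y,f')]=\big([X,Y],\,X(f')-Y(f)+\eta(X,Y)\big)\,.$$
Here $N_x$ is the group of spherical periods of $\eta$. The Lie algebra $\Sec_c(A)$ integrates for every $M$ and every $\eta$. For $M=S^2\times S^2$ with areas $1$ and $\sqrt2$, the subgroups $H_x$ are not closed, and no groupoid exists.
\end{example}

\begin{example}
Multiply the linear Poisson structure on $\mathfrak{su}(2)^*=\R^3$ by a positive smooth function of $|x|^2$. Choose the function so that the symplectic area of the sphere of radius $R$ has an isolated critical point at some $R>0$. This Poisson manifold has no symplectic groupoid \cite{CF2}. Its Lie algebra $C^\infty_c(\R^3)$ nevertheless comes from a regular Lie group.
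\end{example}

\section{Higher ranks and contact Courant algebroids}

We close with two adaptations of classical examples. They show that the theorem fails for the two nearest larger classes of brackets.

\begin{example}
Locality alone is not sufficient in rank two (cf.\ \cite{Le}). Consider $C^\infty(S^1,\mathbb C)$ with the bracket $[f,h]=fh'-f'h$, as a real local Lie algebra. Suppose that it came from a regular Lie group. The adjoint action of the one-parameter subgroup generated by the constant function $i$ would solve $\pa_\tau f=\pm if'$ for all $\tau\in\R$ and all smooth initial values. The $n$th Fourier coefficient would be multiplied by $e^{\mp n\tau}$. This is impossible for an initial value which is not analytic.
\end{example}

\begin{example}
The sections of a contact Courant algebroid $\cE$ carry a Loday bracket \cite{Gr13}. Dividing by the span of the squares $\{X,X\}$, we get a Lie algebra $\g(\cE)$. It need not come from a regular Lie group, even for a trivial line bundle over the circle.

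Let $\gk=\mathfrak{su}(2)\oplus\mathfrak{su}(2)$, with the invariant product $\langle\cdot,\cdot\rangle$ given by the Killing form of the first summand plus $\sqrt2$ times that of the second. Take the standard transitive Courant algebroid
$$\cE=\sT S^1\oplus(S^1\times\gk)\oplus\sT^*S^1\,.$$
On sections of the last two summands its bracket is $\{u+\alpha,u'+\alpha'\}=[u,u']+\langle\xd u,u'\rangle$. The squares span the exact one-forms. So $\g(\cE)$ contains the central extension of $C^\infty(S^1,\gk)$ by a line $\R z$, with the cocycle $\oint\langle\xd u,u'\rangle$.

Let $\Omega$ be the corresponding invariant two-form on the loop group of $SU(2)\times SU(2)$. Its spherical periods form the dense group $\lambda_0(\mathbb Z+\sqrt2\,\mathbb Z)$, for some $\lambda_0\ne0$ \cite[Ch.~4]{PS}. Represent a sphere by a smooth map $f$ of $I^2$ which sends the boundary to $1$. Choose a real one-form $\nu$ on $I^2$ with $\xd\nu=-f^*\Omega$, vanishing along three sides. The logarithmic derivative of $f$ plus $\nu z$ is then a flat $\g(\cE)$-valued form.

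Flat forms on a square integrate to maps into any regular Lie group with the given Lie algebra \cite[\S40]{KM}. In such a group we would therefore have $\exp(\lambda z)=1$ for every period $\lambda$. By density this would hold for all real $\lambda$, which contradicts $z\ne0$.

The periods here come from $\pi_3(SU(2))$. Group multiplication extends the generating three-sphere to a map $S^3\times SU(2)\to SU(2)$, so Lemma \ref{lGot} has no analogue for three-spheres.
\end{example}

\end{document}
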